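\documentclass[a4paper,11pt,twoside,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title{Cancellation and non-orientable limits for the Ginzburg-Landau equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Throughout this paper, $(M,g)$ is a closed Riemannian manifold of dimension $n \geq 3$, and $L$ is a Hermitian line bundle over it. We write a unitary connection locally as $D_A = d - iA$, where $A$ is real, and we put $F_A = dA$. Brackets denote the real part of the Hermitian metric. The self-dual Ginzburg-Landau equations for a connection $A$ and a section $\phi$ read
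\begin{equation} \label{GL}
\eps^2 \, d^* F_A = \langle D_A \phi,i\phi \rangle, \qquad D_A^* D_A \phi = \frac{1}{2\eps^2} \, (1 - |\phi|^2) \, \phi.
\end{equation}
Their solutions are the critical points of the energy with density
\[e_\eps(A,\phi) = \eps^2 \, |F_A|^2 + |D_A \phi|^2 + \frac{1}{4\eps^2} \, (1 - |\phi|^2)^2.\]

A. Pigati and D. Stern \cite{PS} proved that a sequence of solutions with bounded energy and $\eps \to 0$ has two kinds of limit. Along a subsequence, $e_\eps/2\pi$ converges to the weight of a stationary integral varifold of codimension $2$. If $M$ is oriented, $F_A/2\pi$ converges to an integral cycle, whose mass is at most that of the varifold. The two masses differ if vortex sheets of opposite orientation cancel in the limit. \\

We are interested in the case where the limit is supported on a closed, connected, embedded minimal submanifold $S$ of codimension $2$. We say that the solutions \emph{concentrate on $S$ with multiplicity $m$ and degree $d \geq 0$} if
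\[e_\eps(A,\phi) \, d\mathrm{vol} \to 2\pi m \, dH^{n-2}|_S\]
and $\phi$ has winding number $\pm d$ around the normal discs of a fixed small radius. Thus $m$ is the multiplicity of the varifold and $d$ is that of the cycle. If the normal bundle $NS$ is not orientable, then necessarily $d = 0$. \\

The converse problem asks which triples $(S,m,d)$ occur. S. Brendle \cite{Bre} studied the case $m = d = 1$ for nondegenerate $S$ by a glueing method, which requires an orientation of the normal planes. G. De Philippis and A. Pigati \cite{DP} treated this case variationally, and M. Badran and M. del Pino \cite{BdP} obtained precise asymptotics. Solutions with $m = d > 1$ arise from the work of S. Bradlow \cite{Bra} on K\"ahler manifolds, and Y. Li and G. Orriols \cite{LO} recently analyzed minimizers with $m = d > 1$ in general. In all of these results $NS$ is orientable and there is no cancellation. \\

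We show that cancellation occurs in every dimension and with every multiplicity, for an open set of metrics and without any symmetry. Let
\[J = -\Delta - Q, \qquad Q(\xi,\xi) = \sum_{i,k} \langle \II(X_i,X_k),\xi \rangle^2 + \sum_i R(X_i,\xi,\xi,X_i),\]
be the Jacobi operator of $S$. Here $\{X_i\}$ is an orthonormal frame of $S$, and the curvature term is positive on the round sphere. We call $S$ nondegenerate if $J$ is invertible. Suppose that $\nu_2$ is a unit normal vector field along $S$, and let $\nu_1$ be a unit normal vector orthogonal to it. In general $\nu_1$ is defined only up to sign. The following condition does not depend on this sign:
\begin{equation} \label{H}
\begin{aligned}
&J\nu_1 = -\mu \, \nu_1 \text{ for a positive function $\mu$, and} \\
&{-\Delta} + Q(\nu_1,\nu_1) - Q(\nu_2,\nu_2) \text{ is a positive operator on functions.}
\end{aligned}
\end{equation}
Under this condition, $\nu_1$ is a strict local minimum of the second variation of area among normal fields of unit length, and area decreases everywhere when $S$ moves in the direction $\nu_1$. \\

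\begin{theorem} \label{main}
Let $S$ be a nondegenerate minimal submanifold of codimension $2$ which satisfies \eqref{H}. Let $m \geq 2$ be an integer, which we assume to be even if $NS$ is not orientable. Then there is a set $\Sigma \subset (0,1)$ with $\int_\Sigma d\eps/\eps < \infty$ such that \eqref{GL} has a solution for every $\eps \in (0,1) \setminus \Sigma$, with the following properties as $\eps \to 0$.

(i) The solutions concentrate on $S$ with multiplicity $m$.

(ii) If $m$ is even, then $L$ is trivial, the degree is $0$, and $F_A \to 0$ in the sense of distributions. If $m$ is odd, then $c_1(L)$ is dual to $S$ and the degree is $1$.

(iii) The zero set of $\phi$ is a smooth submanifold. It meets each normal disc transversally in $m$ points
\[\exp \Big ( \eps \, \big ( j - \tfrac{m+1}{2} \big ) \, \ell \, \nu_1 + O(\eps) \Big ), \qquad 1 \leq j \leq m,\]
where $\ell = (2 + o(1)) \, |\log \eps|$. The signs of these zeros alternate.
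\end{theorem}

\vspace{2mm}

For example, suppose that $S$ is a minimal hypersurface, one-sided or two-sided, of a totally geodesic hypersurface with unit normal $\nu_2$ and positive Ricci curvature. Then \eqref{H} holds if the sectional curvatures of the planes containing $\nu_2$ are nonpositive. The hypotheses of Theorem \ref{main} are open, and they restrict the topology only through the existence of $\nu_2$. \\

\begin{corollary} \label{open}
Let $S_0$ be a closed connected submanifold of codimension $2$ in a closed manifold $M$, and suppose that $S_0$ has a nowhere vanishing normal vector field. We do not assume that $S_0$ or its normal bundle is orientable. For a nonempty open set of metrics on $M$, there is a nondegenerate minimal submanifold $S$ isotopic to $S_0$ such that, for each even $m \geq 2$, solutions of \eqref{GL} concentrate on $S$ with multiplicity $m$ and degree $0$.
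\end{corollary}

\vspace{2mm}

The mechanism is a balance of two forces. Neighbouring sheets attract each other, and the curvature pushes them away from $S$. Our second theorem shows that cancellation is impossible when the curvature has the opposite sign. It applies to arbitrary solutions. \\

\begin{theorem} \label{obstruction}
Suppose that $Q$ is negative definite at every point of $S$. If solutions of \eqref{GL} concentrate on $S$ with multiplicity $m$ and degree $d$, then $m = d$. In particular, if $NS$ is not orientable, then $S$ is a nondegenerate minimal submanifold on which no sequence of solutions concentrates with any multiplicity $m \geq 1$.
\end{theorem}

\vspace{2mm}

These theorems do not settle the converse problem completely. We do not treat the pairs with $1 < d < m$, the existence question for normal bundles without a nowhere vanishing section, or the exceptional values $\eps \in \Sigma$. \\

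The closest precedent for Theorem \ref{main} is the construction of clustered interfaces for the Allen-Cahn equation by M. del Pino, M. Kowalczyk, J. Wei and J. Yang \cite{DKWY}. The reduction to a system of Jacobi-Toda type and the need for a nonresonance condition both appear there. We exclude resonances by following eigenvalues as the parameter varies, an idea used by A. Malchiodi and M. Montenegro \cite{MM}. In codimension $2$ the reduced system is vector-valued, since the chain of sheets can turn and bend in the normal plane. Condition \eqref{H} controls these additional modes for all $m$ at once. Interacting vortices have also been glued in the plane by F. Ting and J. Wei \cite{TW}, and along helices in $\R^3$, for the equation without gauge field, in \cite{DPMR}. \\

Section 2 contains a Liouville theorem for the linearized operator and a formula for the interaction energy of a chain of vortices and antivortices in the plane. \\

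In Section 3, we place such a chain in each normal plane of $S$. The energy of this approximate solution is a first order functional of the positions of the sheets, and we read off the projected error from its Euler-Lagrange expression. \\

In Sections 4 and 5, we invert a modification of the gauge-fixed linearized operator and correct the approximate solution. The gauge fixing and the general scheme are those of \cite{Bre}. \\

In Section 6, we solve the equations for the positions and prove Theorem \ref{main} and Corollary \ref{open}. Theorem \ref{obstruction} is proved in Section 7. \\

\section{Vortices and antivortices on $\R^2$}

Multiplying the metric by $\eps^{-2}$ reduces \eqref{GL} to the case $\eps = 1$. In this normalization, we associate with a pair $U = (A,\phi)$ the function $h = \frac{1}{2} \, (1 - |\phi|^2)$ and the error term
\[\EE(U) = \big ( d^* F_A - \langle D_A \phi,i\phi \rangle, \; D_A^* D_A \phi - h \, \phi \big ).\]
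The first variation of the energy in the direction $\Phi = (a,f)$ is $2 \int \langle \EE(U),\Phi \rangle$. The infinitesimal gauge transformations and their adjoint are
\[T_U u = (du,iu\phi), \qquad T_U^*(a,f) = d^* a + \langle f,i\phi \rangle.\]
Adding $T_U T_U^*$ to the linearization of $\EE$ at $U$, we obtain the elliptic operator
\begin{align*}
\LL_U(a,f) = \big ( &(d^* d + dd^*) a + |\phi|^2 \, a + 2 \, \langle iD_A \phi,f \rangle, \\
&D_A^* D_A f + (|\phi|^2 - h) \, f + 2i \, a \cdot D_A \phi \big ).
\end{align*}

In polar coordinates, the vortex of degree one on $\R^2$ is
\[A_0 = (1 - b(r)) \, d\theta, \qquad \phi_0 = \rho(r) \, e^{i\theta},\]
where $b = r\rho'/\rho$ and $*F_{A_0} = h_0 = \frac{1}{2} \, (1 - \rho^2)$. The functions $1 - \rho$ and $b$ and all their derivatives are $O(e^{-r})$ at infinity (see \cite{JT,BdP}). The energy density is $e_0 = 2 \, (\rho'^2 + h_0^2)$, and its integral is $2\pi$. The vortex equations imply that the stress tensor vanishes:
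\begin{equation} \label{stress}
\langle D_\alpha \phi_0,D_\beta \phi_0 \rangle + \sum_\gamma F_{\alpha\gamma} \, F_{\beta\gamma} = \frac{1}{2} \, e_0 \, \delta_{\alpha\beta}.
\end{equation}
Hence the translation modes $Y_\xi = (F_{A_0}(\xi,\cdot),D_\xi \phi_0)$ satisfy $\int_{\R^2} |Y_\xi|^2 = \pi \, |\xi|^2$. The antivortex $(-A_0,\overline{\phi}_0)$ has the corresponding properties. \\

Now regard the vortex as a solution on $\R^{n-2} \times \R^2$, with coordinates $(x,y)$. Its linearized operator has the form $\LL_0 = -\Delta_x + \LL^\perp$, where $\LL^\perp$ acts in the variable $y$. On the $dx$-components of $a$, the operator $\LL^\perp$ is $-\Delta_y + \rho^2$, which is strictly positive. On the other components it is the planar operator. That operator annihilates the $Y_\xi$ and is coercive on their orthogonal complement in $L^2(\R^2)$; see \cite{St} and \cite[Section 2]{Bre}. Therefore, if $\PP_0$ is the fibrewise orthogonal projection onto the span of the $Y_\xi$, then
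\begin{equation} \label{coercive}
\LL_0 + \PP_0 \geq c > 0 \quad \text{on } L^2(\R^{n-2} \times \R^2).
\end{equation}

\begin{proposition} \label{liouville}
If $\Phi$ is bounded in $\CC^2(\R^{n-2} \times \R^2)$ and $(\LL_0 + \PP_0) \, \Phi = 0$, then $\Phi = 0$.
\end{proposition}

\textbf{Proof.}
Let $\eta = \exp(-\delta \, (1 + |x|^2 + |y|^2)^{1/2})$. On each fibre, the kernel of $\eta \, \PP_0 \, \eta^{-1} - \PP_0$ is bounded by $C \, e^{-|y|-|y'|} \, (e^{\delta |y-y'|} - 1)$. So this operator has norm $O(\delta)$ on $L^2$. Testing the equation with $\eta^2 \, \Phi$ gives
\[\int \langle (\LL_0 + \PP_0)(\eta \, \Phi),\eta \, \Phi \rangle \leq \int |\nabla \eta|^2 \, |\Phi|^2 + C\delta \int \eta^2 \, |\Phi|^2 \leq C\delta \int \eta^2 \, |\Phi|^2.\]
For small $\delta$, this is compatible with \eqref{coercive} only if $\Phi = 0$. \qed \\

We put $\sigma_j = (-1)^j$. Given points $z_1,\ldots,z_m \in \R^2$, let $(A_j,\phi_j)$ be the vortex of degree $\sigma_j$ centered at $z_j$. We denote by $W(z)$ the energy of the pair $(\sum A_j,\prod \phi_j)$. As usual, $I_0$, $K_0$ and $K_1 = -K_0'$ are the modified Bessel functions. \\

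\begin{proposition} \label{interaction}
There is a constant $\kappa > 0$ with the following property. If $\ell$ is large and $|z_j - z_k| = |j - k| \, \ell + O(1)$ for all $j,k$, then
\[W(z) = 2\pi m - \kappa \sum_{j=1}^{m-1} K_0(|z_{j+1} - z_j|) + O(e^{-3\ell/2}).\]
Each derivative of the remainder with respect to $z$ satisfies a bound of the same form.
\end{proposition}

\textbf{Proof.}
The mean of $K_0(|y - y'|)$ over the circle $|y'| = s$ is $I_0(\min\{s,|y|\}) \, K_0(\max\{s,|y|\})$. Consequently, if $v$ is radial, integrable and $O(e^{-2r})$ at infinity, then
\begin{equation} \label{conv}
K_0 * v = \Big ( \int_{\R^2} I_0 \, v \Big ) \, K_0 + O(e^{-3r/2}) \quad \text{as } r \to \infty.
\end{equation}
The function $u = -\log \rho$ satisfies $(1 - \Delta) u = 2\pi \delta_0 + (u - h_0)$ and $0 \leq u - h_0 \leq u^2$. By \eqref{conv}, we have $h_0 = q \, K_0 + O(e^{-3r/2})$ for some $q > 0$. A second application of \eqref{conv} gives
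\begin{equation} \label{kappa}
4 \, h_0 * e_0 = \kappa \, K_0 + O(e^{-3r/2}), \qquad \kappa = 4q \int_{\R^2} I_0 \, e_0.
\end{equation}
This expansion may be differentiated. In the term $(h_0 - qK_0) * e_0$ we put the derivatives on $e_0$. The remainder in \eqref{conv} solves $(1 - \Delta)(\cdot) = 2\pi v$ away from the origin, so interior estimates apply to it.

Write $\rho_j$, $h_j$, $e_j$ for the translates of $\rho$, $h_0$, $e_0$ to $z_j$. The product pair satisfies $*F_A = \sum \sigma_j h_j$ and $|\phi|^2 = \prod (1 - 2h_j)$, as well as
\begin{align*}
|D_A \phi|^2 &= |\phi|^2 \, \Big ( \big | \sum \nabla \log \rho_j \big |^2 + \big | \sum \sigma_j \, \nabla \log \rho_j \big |^2 \Big ) \\
&= 2 \sum_j |\nabla \rho_j|^2 \prod_{i \neq j} (1 - 2h_i) + 2 \sum_{j \neq k, \, \sigma_j = \sigma_k} \nabla h_j \cdot \nabla h_k \prod_{i \neq j,k} (1 - 2h_i).
\end{align*}
So the energy density is a polynomial in the smooth, exponentially decaying functions $h_j$, $\nabla h_j$, $|\nabla \rho_j|^2$. The monomials involving a single index add up to $\sum e_j$. A monomial involving two indices that differ by at least $2$ has integral $O(e^{-3\ell/2})$, together with its derivatives. The monomials involving exactly the indices $j$ and $k = j + 1$ add up to
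\[-2 \, h_j \, e_k - 2 \, h_k \, e_j + 4 \, h_j^2 \, h_k^2.\]
The last term again has integral $O(e^{-3\ell/2})$. The first two contribute $-4 \, (h_0 * e_0)(z_k - z_j)$, and we conclude by \eqref{kappa}. \qed \\

\section{Construction of the approximate solutions}

From now until the end of Section 6, the hypotheses of Theorem \ref{main} are in force. We define $\ell = \ell(\eps)$ by
\begin{equation} \label{ell}
\kappa \, K_1(\ell) = 2\pi \, \eps^2 \, \ell.
\end{equation}
Then $d\ell/d|\log \eps| \to 2$ as $\eps \to 0$. We write $O_*(\eps^a)$ for a quantity bounded by $C \, \eps^a \, \ell^C$. In particular, $e^{-\ell} = O_*(\eps^2)$. \\

We fix $\gamma = \frac{1}{10}$. The symbol $\|\cdot\|_{k,\gamma}$ denotes the H\"older norm, on $M$ or on $S$, for the rescaled metric $g_\eps = \eps^{-2} \, g$. For normal vector fields, the norm $\|\cdot\|_{\CC^{k,\gamma}}$ and the operators $\nabla$, $\Delta$, $J$ refer to the original metric on $S$. Note that
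\begin{equation} \label{scales}
\|s\|_{\CC^{0,\gamma}} \leq C \, \eps^{-\gamma} \, \|s\|_{0,\gamma}.
\end{equation}

We parametrize a neighborhood of $S$ by $(x,y) \mapsto \exp_x(\eps y)$, where $y \in NS_x$. Let $X_i$ be the horizontal lifts of a $g_\eps$-orthonormal frame of $S$, and let $\partial_\alpha$ be an orthonormal basis of the fibre. The standard expansion in Fermi coordinates is
\begin{equation} \label{fermi}
\begin{aligned}
&g_\eps(X_i,X_k) = \delta_{ik} - 2\eps \, \langle \II_{ik},y \rangle + O(\eps^2 |y|^2), \\
&g_\eps(X_i,\partial_\alpha) = O(\eps^2 |y|^2), \qquad g_\eps(\partial_\alpha,\partial_\beta) = \delta_{\alpha\beta} + O(\eps^2 |y|^2), \\
&\det(g_\eps(X_i,X_k))^{1/2} = 1 - \tfrac{1}{2} \, \eps^2 \, Q(y,y) + O(\eps^3 |y|^3).
\end{aligned}
\end{equation}
The last line uses the minimality of $S$. \\

The two choices of $\nu_1$ form a double cover $\hat{S}$ of $S$, with deck transformation $\iota$. It is disconnected precisely when $NS$ is orientable. Our glueing data are $m$-tuples $z = (z_1,\ldots,z_m)$ of normal vector fields on $\hat{S}$ such that $z_j \circ \iota = z_{m+1-j}$ and
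\begin{equation} \label{admissible}
\big \| z_j - \big ( j - \tfrac{m+1}{2} \big ) \, \ell \, \nu_1 \big \|_{\CC^{2,\gamma}} \leq K.
\end{equation}
Such data will be called admissible. The constant $K$ is independent of $\eps$ and will be fixed in Section 6. All estimates are uniform in admissible $z$. \\

Let $\chi$ be a smooth function with $\chi = 1$ on $(-\infty,0]$ and $\chi = 0$ on $[1,\infty)$. We multiply $1 - \rho$ and $b$ by $\chi(r - 4\ell)$ and keep the same names. This produces errors of size $O_*(\eps^8)$, which are negligible in what follows. \\

Choose $\nu_1$ locally, and identify $NS_x$ with $\mathbb{C}$ by means of the frame $(\nu_1,\nu_2)$. Put $\omega = \langle \nabla \nu_1,\nu_2 \rangle$ and $y - z_j(x) = r_j \, e^{i\theta_j}$. We define
\[A_j = \sigma_j \, \big ( (1 - b(r_j)) \, d\theta_j - b(r_j) \, \omega \big ), \qquad \phi_j = \rho(r_j) \, e^{i\sigma_j \theta_j},\]
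and
\[U = (A,\phi) = \Big ( \sum_j A_j,\prod_j \phi_j \Big ).\]
If $m$ is odd, we choose $\nu_1$ globally. If $m$ is even, reversing $\nu_1$ replaces $\theta_j$ by $\pi - \theta_{m+1-j}$ and $\omega$ by $-\omega$. Since $\sigma_{m+1-j} = -\sigma_j$, it replaces $(A_j,\phi_j)$ by $(A_{m+1-j},-\phi_{m+1-j})$. Thus $U$ is well defined in both cases. \\

For $|y| \geq (m + 5) \, \ell$, we have $D_A \phi = 0$ and
\[\phi = e^{i\vartheta} \, (y/|y|)^{\sum \sigma_j}, \qquad \vartheta = \sum_j \sigma_j \arg(1 - z_j/y).\]
We apply the gauge transformation $\exp(-i \, (1 - \chi(|y| - (m + 5)\ell)) \, \vartheta)$. The pair then extends to the rest of $M$ as a flat connection with a parallel unit section. The bundle $L$ obtained in this way does not depend on $z$. It is trivial if $m$ is even, and its first Chern class is dual to $S$ if $m$ is odd. In the trivializations just described, $\|\phi\|_{2,\gamma}$, $\|A\|_{1,\gamma}$ and $\|F_A\|_{1,\gamma}$ are uniformly bounded. \\

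We shall use the following \emph{standard chart} at a point $x_0 \in S$. We take $g_\eps$-normal coordinates $x$ on $S$ with $|x| \leq 2$, and we rotate the normal frame so that it is parallel along rays from $x_0$. The rotation changes each $(A_j,\phi_j)$ by a gauge transformation, and in the new frame $\omega = O(\eps^2)$. In this chart,
\begin{equation} \label{chart}
\begin{aligned}
&g_\eps = dx^2 + dy^2 - 2\eps \, \langle \II_{ik}(x_0),y \rangle \, dx^i \, dx^k + O_*(\eps^2), \\
&z_j(x) = z_j(x_0) + \eps \, \nabla z_j(x_0) \, x + O_*(\eps^2),
\end{aligned}
\end{equation}
where the remainders are measured in $\|\cdot\|_{2,\gamma}$. \\

\begin{proposition} \label{error}
We have $\|\EE(U)\|_{0,\gamma} = O_*(\eps^2)$.
\end{proposition}

\textbf{Proof.}
Consider first a single pair $U_j = (A_j,\phi_j)$ in a standard chart. We compare it with the pull-back of the planar solution under the affine map $(x,y) \mapsto y - z_j(x_0) - \eps \, \nabla z_j(x_0) \, x$. The sections differ by $O_*(\eps^2)$ in $\|\cdot\|_{2,\gamma}$, and the connections and curvatures differ by $O_*(\eps^2)$ in $\|\cdot\|_{1,\gamma}$.

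The linear part of this affine map differs from a Riemannian submersion by $O_*(\eps^2)$. Hence the pull-back solves the Euclidean equations up to $O_*(\eps^2)$. It remains to consider the term of order $\eps$ in the metric. Up to $O_*(\eps^2)$, we may let it act on a vortex which is independent of $x$ and has no $dx$-components. On such a pair it acts only through the $y$-derivative of the volume element, that is, through the trace of $\II$. This trace is zero, so $\|\EE(U_j)\|_{0,\gamma} = O_*(\eps^2)$.

By the Leibniz rule, $\EE(U)$ is a combination of the $\EE(U_j)$ with bounded coefficients, plus terms containing two factors from the list $h_j$, $D_{A_j} \phi_j$ with different indices. The latter terms are $O(e^{-\ell}) = O_*(\eps^2)$. \qed \\

For a normal vector $\xi$, let
\[Z_{j,\xi} = \Big ( F_{A_j}(\xi,\cdot), \; D_{A_j,\xi} \phi_j \prod_{k \neq j} \phi_k \Big ).\]
Let $Y_{j,\xi}$ be obtained from $Z_{j,\xi}$ by discarding the horizontal components of the $1$-form and multiplying by $\chi(r_j - \ell/3)$. The pairs $Y_{j,\xi}$ are of class $\CC^{2,\gamma}$, and their supports are disjoint for different $j$. For a pair $\Psi$, we define normal vector fields $\Pi_j \Psi$ and a pair $\PP \Psi$ by
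\[\langle \Pi_j \Psi(x),\xi \rangle = \frac{1}{\pi} \int_{NS_x} \langle \Psi,Y_{j,\xi} \rangle \, dy, \qquad \PP \Psi = \sum_j Y_{j,\Pi_j \Psi}.\]
In the integral, $1$-forms are restricted to the fibre, which carries its Euclidean metric. The sum $\PP \Psi$ does not depend on the sign of $\nu_1$. Finally, we put
\[\mathcal{T}_j(z) = Jz_j + \ell \sum_{|k-j|=1} G(z_j - z_k), \qquad G(w) = \frac{K_1(|w|)}{K_1(\ell)} \, \frac{w}{|w|}.\]

\begin{proposition} \label{projection}
We have $\|\Pi_j \EE(U) + \eps^2 \, \mathcal{T}_j(z)\|_{\CC^{0,\gamma}} \leq C \, \eps^{5/2}$.
\end{proposition}

\textbf{Proof.}
The pair $U_j$ is the pull-back, under $(x,y) \mapsto (x,y - z_j(x))$, of the corresponding pair with $z_j = 0$. Since $dr$ and $d\theta + \omega$ vanish on horizontal vectors, this implies
\begin{align*}
&D_{A_j,X_i} \phi_j = -\eps \, D_{A_j,\nabla_i z_j} \phi_j, \\
&F_{A_j}(X_i,\partial_\alpha) = -\eps \, F_{A_j}(\nabla_i z_j,\partial_\alpha), \qquad F_{A_j}(X_i,X_k) = O_*(\eps^2).
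\end{align*}
The vertical components are those of the planar solution. None of these quantities involves second derivatives of $z$. Integrating over the fibres, we may therefore write the energy of $U$ as
\[\int_S \Lambda(x,z,\nabla z) \, d\mathrm{vol}_{g_\eps},\]
where $\Lambda$ is a smooth function.

We expand $\Lambda$ in powers of $\eps$, using \eqref{fermi}. The term of order zero is $W(z)$, and there is no term of order one. The terms of order two can be computed for each sheet separately, because products of tails of different sheets contribute $O_*(\eps^4)$. For the $j$-th sheet there are three such terms. The horizontal derivatives give $\pi \eps^2 \, |\nabla z_j|^2$, by \eqref{stress}. The perturbation of the vertical metric and its area element gives nothing, again by \eqref{stress}. The horizontal volume element gives
\[-\frac{\eps^2}{2} \int_{NS_x} Q(y,y) \, e_0(y - z_j) \, dy = -\pi \eps^2 \, Q(z_j,z_j) - c_0 \, \eps^2 \, \mathrm{tr} \, Q,\]
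where $c_0$ is a universal constant. Thus
\[\Lambda = W(z) + \pi \eps^2 \sum_j \big ( |\nabla z_j|^2 - Q(z_j,z_j) \big ) - m c_0 \, \eps^2 \, \mathrm{tr} \, Q + O_*(\eps^3).\]
The remainder satisfies the same bound after any fixed number of differentiations in the arguments $(x,z,\nabla z)$. Indeed, the metric coefficients are smooth functions of $(x,\eps y)$, and $y$, $z$, $\nabla z$ are $O(\ell)$. By Proposition \ref{interaction} and \eqref{ell}, the Euler-Lagrange expression of $\Lambda$ with respect to $z_j$ equals
\[2\pi \eps^2 \, \mathcal{T}_j(z) + O_*(\eps^3) \quad \text{in } \CC^{0,\gamma}.\]

Now replace $z_j$ by $z_j + t\xi$, where $\xi$ has small support in $S$. This pulls back $U_j$ by the flow of the vertical field $-\xi$. Hence the variation of $U$ is $-Z_{j,\xi}$, up to an infinitesimal gauge transformation. Comparing the two expressions for the first variation of the energy, we obtain
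\[\int_{NS_x} \langle \EE(U),Z_{j,\xi} \rangle_{g_\eps} \, (\det g_\eps)^{1/2} \, dy = \langle -\pi \eps^2 \, \mathcal{T}_j(z) + O_*(\eps^3),\xi \rangle.\]
For $|\xi| = 1$, the difference $Z_{j,\xi} - Y_{j,\xi}$ is $O_*(\eps) + O(e^{-\ell/3}) = O_*(\eps^{2/3})$ in $\|\cdot\|_{0,\gamma}$. By Proposition \ref{error}, the left hand side thus differs from $\pi \, \langle \Pi_j \EE(U),\xi \rangle$ by $O_*(\eps^{8/3})$ in $\|\cdot\|_{0,\gamma}$. We conclude by \eqref{scales}, since $\frac{8}{3} - \gamma > \frac{5}{2}$. \qed \\

\section{Estimates for the operator $\LL_U + \PP$}

The operator $\LL_U$ has small eigenvalues, which come from the translations of the sheets. We remove them by adding $\PP$. \\

\begin{proposition} \label{inverse}
If $\eps$ is small, then $\LL_U + \PP: \CC^{2,\gamma} \to \CC^{0,\gamma}$ is invertible, and
\[\|\Phi\|_{2,\gamma} \leq C \, \|(\LL_U + \PP) \, \Phi\|_{0,\gamma}.\]
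\end{proposition}

\textbf{Proof.}
Since $Y_{j,\xi}$ decays exponentially, $\PP$ is uniformly bounded in the norm $\|\cdot\|_{0,\gamma}$. So $\LL_U + \PP$ is a compact perturbation of a Laplace operator and has index $0$. It suffices to prove the estimate.

Suppose that it fails along a sequence $\eps \to 0$. By Schauder estimates and interpolation, we obtain pairs $\Phi$ with
\[\sup |\Phi| = 1, \qquad \|\Phi\|_{2,\gamma} \leq C, \qquad \|(\LL_U + \PP) \, \Phi\|_{0,\gamma} \to 0.\]
Let $p$ be a point where $|\Phi| = 1$. After passing to a subsequence, one of two cases occurs.

(i) The $g_\eps$-distance from $p$ to the $j$-th sheet is bounded, for some $j$. We use a standard chart, translate $z_j(x_0)$ to the origin, and remove the phases of the $\phi_k$, $k \neq j$, by a gauge transformation. Then $U$ converges locally to a vortex or an antivortex on $\R^{n-2} \times \R^2$, and $\Phi$ converges in $\CC^2_{\mathrm{loc}}$ to a nonzero limit. The fibre integrals $\Pi_j \Phi$ converge by dominated convergence. Hence the limit is annihilated by $\LL_0 + \PP_0$, contrary to Proposition \ref{liouville}.

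(ii) The distance from $p$ to every sheet tends to infinity. Near $p$, we choose the gauge in which $\phi$ is positive. Then $U \to (0,1)$ and $\PP \Phi \to 0$ locally. The limit of $\Phi$ is a bounded nonzero solution of $\Delta \Phi = \Phi$ on $\R^n$, which is impossible. \qed \\

\begin{proposition} \label{commute}
For all $\Phi \in \CC^{2,\gamma}$, we have
\[\|\Pi_j (\LL_U + \PP) \, \Phi - (1 - \eps^2 \Delta) \, \Pi_j \Phi\|_{0,\gamma} \leq O_*(\eps^{2/3}) \, \|\Phi\|_{2,\gamma}.\]
\end{proposition}

\textbf{Proof.}
We use the chart and the gauge of case (i) above, in the region $|y| \leq \ell/3 + 2$. The other sheets are at distance at least $2\ell/3 - C$ from this region. By \eqref{chart}, the coefficients of $\LL_U$ differ there from those of $\LL_0$ by $O_*(\eps)$ in $\|\cdot\|_{0,\gamma}$. Let $\xi$ be a constant unit vector, and put $\tilde{Y} = \chi(|y| - \ell/3) \, Y_\xi$. Then
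\[\|Y_{j,\xi} - \tilde{Y}\|_{2,\gamma} = O_*(\eps), \qquad \LL^\perp \tilde{Y} = O(e^{-\ell/3}) = O_*(\eps^{2/3}).\]
Write $\approx$ for equality up to $O_*(\eps^{2/3}) \, \|\Phi\|_{2,\gamma}$ in the norm $\|\cdot\|_{0,\gamma}$. Integrating by parts in $y$, we find
\[\pi \, \langle \Pi_j \LL_U \Phi,\xi \rangle \approx \int \langle (-\Delta_x + \LL^\perp) \Phi,\tilde{Y} \rangle \, dy \approx -\Delta_x \int \langle \Phi,\tilde{Y} \rangle \, dy \approx -\pi \, \langle \eps^2 \Delta \Pi_j \Phi,\xi \rangle.\]
Moreover, $\Pi_j \PP \Phi \approx \Pi_j \Phi$, because the supports of the $Y_{k,\xi}$ are disjoint and $\int |Y_\xi|^2 = \pi$. \qed \\

\section{From approximate to exact solutions}

\begin{proposition} \label{reduction}
If $\eps$ is small and $z$ is admissible, then there is a pair $\Phi = \Phi(z)$ with $\|\Phi\|_{2,\gamma} = O_*(\eps^2)$ such that
\begin{equation} \label{penalized}
\EE(U + \Phi) + T_{U+\Phi} \, T_U^* \Phi + \PP \Phi = 0.
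\end{equation}
The vector fields $\mathcal{B}_j(z) = \eps^{-2} \, (1 - \eps^2 \Delta) \, \Pi_j \Phi$ satisfy
\begin{equation} \label{B}
\|\mathcal{B}_j(z) - \mathcal{T}_j(z)\|_{\CC^{0,\gamma}} \leq C \, \eps^{1/2}.
\end{equation}
On the set of admissible data, $\mathcal{B}$ is continuous from $\CC^{2,\gamma/2}$ to $\CC^{0,\gamma/2}$.
\end{proposition}

\textbf{Proof.}
Equation \eqref{penalized} has the form
\[\EE(U) + (\LL_U + \PP) \, \Phi + \mathcal{N}(\Phi) = 0,\]
where $\mathcal{N}$ consists of quadratic and cubic terms in $\Phi$ and its first derivatives, with uniformly bounded coefficients. On the unit ball,
\[\|\mathcal{N}(\Phi) - \mathcal{N}(\Phi')\|_{0,\gamma} \leq C \, (\|\Phi\|_{2,\gamma} + \|\Phi'\|_{2,\gamma}) \, \|\Phi - \Phi'\|_{2,\gamma}.\]
By Propositions \ref{error} and \ref{inverse}, the map $\Phi \mapsto -(\LL_U + \PP)^{-1} (\EE(U) + \mathcal{N}(\Phi))$ is a contraction of a closed ball of fixed small radius. Its fixed point has norm $O_*(\eps^2)$. We apply $\Pi_j$ to the equation and use Propositions \ref{projection} and \ref{commute} together with \eqref{scales}. This gives \eqref{B}.

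Finally, fix $\eps$, and let admissible data $z^{(i)}$ converge to $z$ in $\CC^{2,\gamma/2}$. The pairs $\Phi(z^{(i)})$ are bounded in $\CC^{2,\gamma}$. Each limit point in $\CC^{2,\gamma/2}$ solves \eqref{penalized} for $z$ and lies in the ball above, so it equals $\Phi(z)$. The continuity of $\mathcal{B}$ follows. \qed \\

\begin{proposition} \label{exact}
If $\mathcal{B}(z) = 0$, then $U + \Phi$ is gauge equivalent to a smooth solution of the Ginzburg-Landau equations.
\end{proposition}

\textbf{Proof.}
The operator $1 - \eps^2 \Delta$ is injective, so $\PP \Phi = 0$. With $u = T_U^* \Phi$, equation \eqref{penalized} becomes $\EE(U + \Phi) = -T_{U+\Phi} u$. By the gauge invariance of the energy, the two sides are orthogonal in $L^2$. Hence both vanish. Smoothness follows from elliptic regularity in a Coulomb gauge relative to a smooth connection. \qed \\

\section{The balancing condition}

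It remains to solve $\mathcal{B}(z) = 0$. We use the variables
\[\bar{z} = \sum_{j=1}^m z_j, \qquad w_j = z_{j+1} - z_j \quad (1 \leq j \leq m - 1).\]
The field $\bar{z}$ descends to $S$. The fields $w_j$ live on $\hat{S}$ and satisfy $w_j \circ \iota = -w_{m-j}$. All operators below are restricted to fields with this symmetry. \\

Let $H$ be the inverse of the $(m-1) \times (m-1)$ matrix with entries $2$ on the diagonal and $-1$ next to it. The matrix $H$ is symmetric and positive definite. Its entries $H_{jk} = \min\{j,k\} \, (m - \max\{j,k\})/m$ are positive, and its row sums are $t_j = j(m - j)/2$. Since $G$ is odd, we have
\begin{equation} \label{split}
\begin{aligned}
&\sum_j \mathcal{T}_j(z) = J\bar{z}, \\
&\sum_k H_{jk} \, (\mathcal{T}_{k+1}(z) - \mathcal{T}_k(z)) = \mathcal{F}_j(w) := \sum_k H_{jk} \, Jw_k + \ell \, G(w_j).
\end{aligned}
\end{equation}

Put $\delta = 1/\ell$ and $w_j = (\ell + u_j) \, \nu_1 + v_j \, \nu_2$. The function $r^{1/2} \, e^r \, K_1(r)$ is a positive smooth function of $1/r \in [0,\infty)$. Moreover, $|w_j| - \ell$ is a smooth function of $(\delta,u_j,v_j)$ which equals $u_j$ at $\delta = 0$. Consequently,
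\begin{equation} \label{beta}
\ell \, G(w_j) = \beta(\delta,u_j,v_j) \, w_j, \qquad \beta(0,u,v) = e^{-u},
\end{equation}
where $\beta$ is smooth for bounded $(u,v)$ and small $\delta \geq 0$. \\

The transverse displacements $v = (v_1,\ldots,v_{m-1})$ are governed by the operator
\[\mathcal{A} = H \, J_2 + \mu \, \mathrm{diag}(t_j), \qquad J_2 v = \langle J(v \, \nu_2),\nu_2 \rangle.\]

\begin{proposition} \label{transverse}
There is $c > 0$ such that $\int_{\hat{S}} \langle \mathcal{A} v,v \rangle \geq c \, \|v\|_{W^{1,2}}^2$ for all $v$.
\end{proposition}

\textbf{Proof.}
We have $J_2 = -\Delta + |\omega|^2 - Q(\nu_2,\nu_2)$ and $\mu = Q(\nu_1,\nu_1) - |\omega|^2$. So $J_2 + \mu$ is the scalar operator in \eqref{H}. It is positive on $\hat{S}$ as well, since its first eigenfunction lifts to a positive eigenfunction. Now write
\[\mathcal{A} = H \, (J_2 + \mu) + \mu \, (\mathrm{diag}(t_j) - H).\]
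The first term is coercive. The second is nonnegative, because the quadratic form of $\mathrm{diag}(t_j) - H$ is $\frac{1}{2} \sum H_{jk} \, (v_j - v_k)^2$. \qed \\

\begin{proposition} \label{formal}
There are smooth functions $u_j^i$, $v_j^i$, independent of $\ell$, such that for each $k \geq 0$ the fields
\[w_j^{(k)} = \ell \, \nu_1 + \sum_{i=0}^k \ell^{-i} \, (u_j^i \, \nu_1 + v_j^i \, \nu_2)\]
satisfy $\|\mathcal{F}(w^{(k)})\|_{\CC^{0,\gamma}} \leq C_k \, \ell^{-k}$.
\end{proposition}

\textbf{Proof.}
The identity $J\nu_1 = -\mu \, \nu_1$ implies $\langle J(u \, \nu_1),\nu_2 \rangle = -2 \, \omega \cdot du$. Using \eqref{beta}, we obtain
\begin{align*}
\delta \, \langle \mathcal{F}_j(w),\nu_1 \rangle &= -\mu \, t_j + e^{-u_j} + O(\delta), \\
\langle \mathcal{F}_j(w),\nu_2 \rangle &= \sum_k H_{jk} \, (J_2 v_k - 2 \, \omega \cdot du_k) + e^{-u_j} \, v_j + O(\delta).
\end{align*}
Here each $O(\delta)$ is $\delta$ times a smooth function of $\delta$ and the $2$-jet of $(u,v)$. We insert power series in $\delta$. At order zero, we get $u_j^0 = -\log(\mu \, t_j)$ and $\mathcal{A} v^0 = 2H \, (\omega \cdot du^0)$. At order $i \geq 1$, the first equation expresses $\mu \, t_j \, u_j^i$ in terms of coefficients of lower order. The second then expresses $\mathcal{A} v^i$ in terms of $u^i$ and coefficients of lower order.

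Since $\mu > 0$ and $\mathcal{A}$ is invertible, each step has a unique smooth solution. By uniqueness, the solution has the required symmetry under $\iota$. If we stop at order $k$, both expressions above are $O(\delta^{k+1})$. \qed \\

We now fix $K$ in \eqref{admissible} so large that all data with $\|\bar{z}\|_{\CC^{2,\gamma}} + \|w - w^{(0)}\|_{\CC^{2,\gamma}} \leq 1$ are admissible. \\

Let $\mathcal{L}_\ell$ be the linearization of $\mathcal{F}$ at $w^{(k)}$. It is self-adjoint and elliptic, because $G$ is a gradient and $H$ is symmetric and positive definite. Differentiating \eqref{beta}, we obtain
\begin{equation} \label{L}
(\mathcal{L}_\ell \zeta)_j = \sum_i H_{ji} \, J\zeta_i - \ell \, \mu \, t_j \, \langle \zeta_j,\nu_1 \rangle \, \nu_1 + V_j(\delta) \, \zeta_j.
\end{equation}
The endomorphisms $V_j(\delta)$ depend smoothly on $\delta \geq 0$, and $\langle V_j(0) \, \nu_2,\nu_2 \rangle = \mu \, t_j$. The second term in \eqref{L} drives infinitely many eigenvalues through zero as $\ell \to \infty$. This is the origin of the exceptional set $\Sigma$. \\

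\begin{proposition} \label{gap}
There is an integer $p = p(n)$ with the following property. For each $k$, there is a set of finite measure in $(1,\infty)$ outside which $\mathcal{L}_\ell$ is invertible and
\[\|\zeta\|_{\CC^{2,\gamma}} \leq C_k \, \ell^p \, \|\mathcal{L}_\ell \zeta\|_{\CC^{0,\gamma}}.\]
\end{proposition}

\textbf{Proof.}
Suppose that $\mathcal{L}_\ell \zeta = \lambda \, \zeta$, where $|\lambda| \leq \lambda_0$ and $\|\zeta\|_{L^2} = 1$. Write $\zeta = u \, \nu_1 + v \, \nu_2$. We test the equation with $v \, \nu_2$ and integrate the term $\omega \cdot du$ by parts. This gives
\[\int \langle \mathcal{A} v,v \rangle \leq C \, \|u\|_{L^2} \, \|v\|_{W^{1,2}} + (\lambda_0 + C\delta) \, \|v\|_{L^2}^2.\]
We fix a small $\lambda_0 > 0$ and take $\ell$ large. Proposition \ref{transverse} then yields $\|v\|_{L^2} \leq C \, \|u\|_{L^2}$, so $\|u\|_{L^2}$ is bounded from below. By \eqref{L},
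\begin{equation} \label{monotone}
\int \langle (\partial_\ell \mathcal{L}_\ell) \, \zeta,\zeta \rangle = -\sum_j \int \mu \, t_j \, u_j^2 + O(\ell^{-2}) \leq -c.
\end{equation}

Let $\lambda_1(\ell) \leq \lambda_2(\ell) \leq \ldots$ be the eigenvalues of $\mathcal{L}_\ell$. They are locally Lipschitz functions of $\ell$. Where $\lambda_i$ is differentiable, its derivative equals the left hand side of \eqref{monotone} for some normalized eigenfunction. Hence $\lambda_i' \leq -c$ almost everywhere on the set $\{|\lambda_i| \leq \lambda_0\}$. For $0 < s < \lambda_0$, it follows that the set of large $\ell$ with $|\lambda_i(\ell)| \leq s$ is an interval of length at most $2s/c$.

Let $T$ be a large integer. For $\ell \in [T,T + 1]$, we have $\mathcal{L}_\ell \geq -c \, \Delta - CT$. By Weyl's estimate, at most $C \, T^{(n-2)/2}$ of the functions $\lambda_i$ take a value below $1$ on this interval. So the set of $\ell \in [T,T + 1]$ for which $\mathcal{L}_\ell$ has an eigenvalue in $[-T^{-n},T^{-n}]$ has measure at most $C \, T^{-n/2-1}$. These bounds are summable in $T$. Outside a set of finite measure, we therefore have
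\[\|\zeta\|_{L^2} \leq \ell^n \, \|\mathcal{L}_\ell \zeta\|_{L^2}.\]

The Schauder estimate for $HJ$ gives $\|\zeta\|_{\CC^{2,\gamma}} \leq C \, \|\mathcal{L}_\ell \zeta\|_{\CC^{0,\gamma}} + C\ell \, \|\zeta\|_{\CC^{0,\gamma}}$. By interpolation, the last term is at most $\frac{1}{2} \, \|\zeta\|_{\CC^{2,\gamma}} + C \, \ell^{p'} \, \|\zeta\|_{L^2}$, where $p'$ is an integer depending only on $n$. We take $p = n + p'$. \qed \\

\begin{proposition} \label{balance}
For all $\ell$ outside a set of finite measure, there are admissible data $z$ with $\mathcal{B}(z) = 0$.
\end{proposition}

\textbf{Proof.}
Take $k = 2p + 3$, and let $\ell$ be large and outside the exceptional set of Proposition \ref{gap}. We write $w = w^{(k)} + \zeta$ and consider the set
\[\mathcal{K} = \{(\bar{z},\zeta): \|\bar{z}\|_{\CC^{2,\gamma}} + \|\zeta\|_{\CC^{2,\gamma}} \leq \ell^{-p-2}\}.\]
Its elements define admissible data. By \eqref{beta},
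\[\mathcal{F}(w^{(k)} + \zeta) = \mathcal{F}(w^{(k)}) + \mathcal{L}_\ell \zeta + \mathcal{Q}(\zeta), \qquad \|\mathcal{Q}(\zeta)\|_{\CC^{0,\gamma}} \leq C\ell \, \|\zeta\|_{\CC^{0,\gamma}}^2.\]
Put $\mathcal{R} = \mathcal{B}(z) - \mathcal{T}(z)$ and $\mathcal{R}_j' = \mathcal{R}_{j+1} - \mathcal{R}_j$. The operator $J$ is invertible on $S$. By \eqref{split}, the equation $\mathcal{B}(z) = 0$ holds if and only if $(\bar{z},\zeta)$ is a fixed point of the map
\[(\bar{z},\zeta) \mapsto -\Big ( J^{-1} \sum_j \mathcal{R}_j, \; \mathcal{L}_\ell^{-1} \big ( \mathcal{F}(w^{(k)}) + \mathcal{Q}(\zeta) + H\mathcal{R}' \big ) \Big ).\]
By \eqref{B} and Propositions \ref{formal} and \ref{gap}, the image of a point of $\mathcal{K}$ has norm at most
\[C \, \ell^p \, (\ell^{-2p-3} + \ell \cdot \ell^{-2p-4} + \eps^{1/2}).\]
Since $\eps$ is exponentially small in $\ell$, this is less than $\ell^{-p-2}$. So $\mathcal{K}$ is mapped into itself. In the topology of $\CC^{2,\gamma/2}$, the convex set $\mathcal{K}$ is compact, and the map is continuous by Proposition \ref{reduction}. Schauder's theorem provides a fixed point. (A weaker H\"older topology is used for the same purpose in \cite{PR,Bre}.) \qed \\

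\textbf{Proof of Theorem \ref{main}.}
Let $\Sigma$ consist of an interval $[\eps_0,1)$ together with those $\eps$ for which $\ell(\eps)$ is exceptional in Proposition \ref{balance}. Since $d\ell/d|\log \eps| \to 2$, we have $\int_\Sigma d\eps/\eps < \infty$. For $\eps \notin \Sigma$, Propositions \ref{balance} and \ref{exact} give a solution $U + \Phi$ with $\|\Phi\|_{2,\gamma} = O_*(\eps^2)$.

The energy measure for $g$ is $\eps^{n-2}$ times the one for $g_\eps$. The energy of $U$ is supported within $g$-distance $O_*(\eps)$ of $S$, and $\Lambda \to 2\pi m$ uniformly. Adding $\Phi$ changes the square root of the rescaled energy density by $O_*(\eps^2)$ at every point. Since $(M,g_\eps)$ has volume $O(\eps^{-n})$ and $\eps^{n-2} \cdot \eps^{-n} \cdot O_*(\eps^4) \to 0$, this does not affect the limit. This proves (i).

The section $\phi$ is uniformly bounded away from zero outside the discs $r_j \leq 1$. In each of these discs it has a single, uniformly nondegenerate zero of sign $\sigma_j$. These properties persist under a perturbation which is small in $\CC^1$. This proves (iii), and shows that the degree is $|\sum \sigma_j|$.

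Finally, let $m$ be even, and write $\Phi = (a,f)$. With respect to $g$, the form $A$ is $O(\eps^{-1})$ and is supported in a set of volume $O_*(\eps^2)$, while $a = O_*(\eps)$. Thus $A + a \to 0$ in $L^1$, and the curvature tends to $0$ as a distribution. This completes the proof of (ii). \qed \\

\textbf{Proof of Corollary \ref{open}.}
The normal bundle of $S_0$ is the sum of a real line bundle and a trivial line bundle. Let $y_1$ and $y_2$ be the corresponding fibre coordinates, so that $y_1$ is defined up to sign. Choose a metric $g_0$ on $S_0$, and a metric on $M$ which equals
\[\Big ( 1 + \frac{y_2^2 - \mu \, y_1^2}{n - 2} \Big ) \, g_0 + dy_1^2 + dy_2^2\]
near $S_0$, where $\mu$ is a positive constant. Then $S_0$ is totally geodesic, the fields $\nu_\alpha = \partial/\partial y_\alpha$ are parallel along $S_0$, and $Q = \mathrm{diag}(\mu,-1)$. Hence \eqref{H} holds, and $S_0$ is nondegenerate unless $\mu$ belongs to a discrete set.

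By the implicit function theorem, each nearby metric has a nondegenerate minimal submanifold $S$ close to $S_0$. We regard $\langle J\nu_1,\nu_2 \rangle = 0$ as an equation for the angle through which the normal frame is rotated. Its linearization is the invertible operator in the second line of \eqref{H}, acting on odd functions on $\hat{S}$. So this equation remains solvable for nearby metrics. The other requirements in \eqref{H} are strict inequalities, and Theorem \ref{main} applies. \qed \\

Taking $\mu < 0$ in this construction gives examples to which Theorem \ref{obstruction} applies. \\

\section{An obstruction to cancellation}

In this section we prove Theorem \ref{obstruction}. We return to the original metric and to unscaled Fermi coordinates $(x,y)$, with $r = |y|$. We may assume that $M$ is oriented; otherwise we pass to the orientation cover and argue near one component of the preimage of $S$. Consider a sequence of solutions which concentrates on $S$ with multiplicity $m$ and degree $d$. We use the following facts from \cite[Theorem 1.1 and Sections 3--5]{PS}. \\

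(a) We have $|\phi| \leq 1$ and $e_\eps \leq C \, \eps^{-2}$. Moreover, $\int_{B_s(p)} e_\eps \leq C \, s^{n-2}$ for all $p \in M$ and $s \geq \eps$.

(b) We have $|\phi| \to 1$ locally uniformly away from the support of the limit measure.

(c) The function $\xi = \eps \, |F_A| - h/\eps$ satisfies $-\eps^2 \Delta \xi + |\phi|^2 \, \xi \leq C \, \eps^3 \, |F_A|$ in the weak sense.

(d) The tensor $\Theta_{ab} = e_\eps \, g_{ab} - 2 \, \langle D_a \phi,D_b \phi \rangle - 2\eps^2 \sum_c F_{ac} \, F_{bc}$ is divergence free. \\

Near $S$, let $\{X_i\}$ be an orthonormal basis of the orthogonal complement of the normal discs. We define the tangential energy density by
\[\tau = \sum_i \big ( |D_{X_i} \phi|^2 + \eps^2 \, |F_A(X_i,\cdot)|^2 \big ).\]

\begin{proposition} \label{moment}
If $Q$ is negative definite and $r_0$ is small, then
\[\int_{\{r \leq r_0\}} (\tau + r^2 \, e_\eps) \leq C \, \eps^2.\]
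\end{proposition}

For minimizers, a bound of this kind appears in \cite[Remark 1.4]{LO}. The first step below follows an argument of M. Badran, M. Guaraco and A. Halavati \cite{BGH}. \\

\textbf{Proof.}
\emph{Step 1.} By (a), there is a constant $R$ such that $|\phi|^2 \geq \frac{1}{2}$ on at least half of every ball of radius $R\eps$. The Poincar\'e inequality on these balls gives $\int u^2 \leq C \int (\eps^2 \, |du|^2 + |\phi|^2 \, u^2)$ for every function $u$. Testing (c) with $\xi_+$, we obtain $\|\xi_+\|_{L^2} \leq C \, \eps^3 \, \|F_A\|_{L^2} \leq C \, \eps^2$. Hence
\begin{equation} \label{discrepancy}
\int_M (\eps^2 \, |F_A|^2 - \eps^{-2} \, h^2)_+ = \int_M \xi_+ \, (\eps \, |F_A| + h/\eps) \leq C \, \eps^2.
\end{equation}

\emph{Step 2.} Let $\eta$ be a cut-off function supported away from the limit measure, and put $\alpha = \langle D_A \phi,i\phi \rangle/|\phi|^2$. On the support of $\eta$, we have
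\[F_A = -d\alpha, \qquad \eps^2 \, d^* F_A = |\phi|^2 \, \alpha, \qquad -\Delta h + \eps^{-2} \, |\phi|^2 \, h = |D_A \phi|^2,\]
and $|D_A \phi|^2 = |dh|^2/|\phi|^2 + |\phi|^2 \, |\alpha|^2$. We test the second equation with $\eta^2 \alpha$ and the third with $\eta^2 h$. By (b), the term $\int \eta^2 h \, |D_A \phi|^2$ can be absorbed. The result is
\[\int \eta^2 \, e_\eps \leq C \, \eps \int_{\mathrm{supp} \, \eta} e_\eps.\]
Applying this twice, we see that the energy in $\{r_0 \leq r \leq 2r_0\}$ is $O(\eps^2)$.

\emph{Step 3.} Let $k(x)$ be the sectional curvature of the plane $NS_x$. The metric of the normal disc is $dr^2 + (r - kr^3/6 + O(r^4))^2 \, d\theta^2$. Consider the vector field $V = (r - kr^3/6) \, \partial_r$. Along the disc, the symmetric part of $\nabla V$ equals $(1 - kr^2/2) \, g + O(r^3)$. By \eqref{fermi}, its mixed components are $O(r^2)$, and its components along the $X_i$ are $O(r)$ with trace $-Q(y,y) + O(r^3)$.

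On the other hand, $\Theta(X_i,X_j) = e_\eps \, \delta_{ij} + O(\tau)$, and the mixed components of $\Theta$ are $O((\tau \, e_\eps)^{1/2})$. The trace of $\Theta$ along the disc equals $2 \, (\tau + \eps^{-2} h^2 - \eps^2 |F_A|^2)$. Therefore
\begin{align*}
\langle \Theta,\nabla V \rangle &= (2 - kr^2) \, (\tau + \eps^{-2} \, h^2 - \eps^2 \, |F_A|^2) - Q(y,y) \, e_\eps + O(r \, \tau + r^3 \, e_\eps) \\
&\geq \tau + c \, r^2 \, e_\eps - 3 \, (\eps^2 \, |F_A|^2 - \eps^{-2} \, h^2)_+
\end{align*}
for $r \leq 2r_0$, provided that $r_0$ is small. We cut off $V$ in the region $r_0 \leq r \leq 2r_0$ and use (d). The cut-off error is $O(\eps^2)$ by Step 2, and the claim follows from \eqref{discrepancy}. \qed \\

\textbf{Proof of Theorem \ref{obstruction}.}
Let $\lambda_\eps$ be the projection to $S$ of the measure $\eps^{-2} \, (\tau + r^2 e_\eps) \, d\mathrm{vol}$ on $\{r \leq r_0\}$. Its mass is bounded by Proposition \ref{moment}. Given $N > 0$, let $S_N$ be the set of $x \in S$ such that $\lambda_\eps(B_s(x)) \leq N \, s^{n-2}$ for all $s > 0$. By the maximal inequality, $S \setminus S_N$ has measure at most $C/N$.

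Choose points $x_\eps \in S_N$, and rescale by $\eps^{-1}$ around them. By (a) and elliptic estimates in local Coulomb gauges, a subsequence converges smoothly, up to gauge, to a solution on $\R^{n-2} \times \R^2$. The limit has $\tau = 0$, so it is the pull-back of a solution on $\R^2$. The energy density of this planar solution is bounded and has second moment at most $CN$. In particular, its energy is finite.

We claim that the planar solution has degree $\pm d$. Suppose that $|\phi| \leq \frac{1}{2}$ at a point of the disc over $x_\eps$ with $R\eps \leq r \leq r_0/2$. By the gradient bound in (a), a ball of radius $c\eps$ around this point carries energy at least $c' \, \eps^{n-2}$. The definition of $S_N$ then forces $R^2 \leq CN$. So for large $R$ the winding numbers on the circles $r = R\eps$ and $r = r_0/2$ agree, which proves the claim. By a theorem of C. H. Taubes \cite{Ta}, a planar solution with finite energy and degree $\pm d$ has energy exactly $2\pi d$.

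For $x \in S$, let $E_R(x)$ be the energy in the part of $\{r \leq R\eps\}$ lying over $B_\eps(x)$, divided by the volume of $B_\eps(x) \subset S$. Since the points $x_\eps$ were arbitrary, we have shown that
\[2\pi d - CN/R^2 - o(1) \leq E_R \leq 2\pi d + o(1)\]
uniformly on $S_N$, for fixed $N$ and $R$. On all of $S$, we have $E_R \leq CR^2$ by (a). The integral of $E_R$ over $S$ equals the energy in $\{r \leq R\eps\}$ up to $o(1)$. The energy in $\{R\eps \leq r \leq r_0\}$ is at most $C/R^2$, by Proposition \ref{moment}. Letting $\eps \to 0$, we obtain
\[|m - d| \leq C \, \Big ( \frac{1}{N} + \frac{N}{R^2} \Big ) \ \text{ if } m \leq d, \qquad |m - d| \leq C \, \Big ( \frac{R^2}{N} + \frac{1}{R^2} \Big ) \ \text{ if } m \geq d.\]
In either case, the right hand side can be made arbitrarily small. Hence $m = d$.

If $NS$ is not orientable, the winding number of $\phi$ changes sign along some loop in $S$. Since it is locally constant, $d = 0$, and so $m = 0$. Finally, $J$ is positive definite, so $S$ is nondegenerate. \qed \\

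\begin{thebibliography}{99}

\bibitem{BdP} M. Badran and M. del Pino, \emph{Solutions of the Ginzburg-Landau equations concentrating on codimension-2 minimal submanifolds}, arXiv:2211.03131.

\bibitem{BGH} M. Badran, M. A. M. Guaraco and A. Halavati, \emph{Integral curvature estimates and geodesic limits for stable abelian Higgs fields}, arXiv:2609.21893.

\bibitem{Bra} S. Bradlow, \emph{Vortices in holomorphic line bundles over closed K\"ahler manifolds}, Comm. Math. Phys. 135 (1990).

\bibitem{Bre} S. Brendle, \emph{On solutions to the Ginzburg-Landau equations in higher dimensions}, arXiv preprint (2003).

\bibitem{DPMR} J. D\'avila, M. del Pino, M. Medina and R. Rodiac, \emph{Interacting helical vortex filaments in the three-dimensional Ginzburg-Landau equation}, J. Eur. Math. Soc. 24 (2022).

\bibitem{DP} G. De Philippis and A. Pigati, \emph{Non-degenerate minimal submanifolds as energy concentration sets: a variational approach}, arXiv:2205.12389.

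\bibitem{DKWY} M. del Pino, M. Kowalczyk, J. Wei and J. Yang, \emph{Interface foliation near minimal submanifolds in Riemannian manifolds with positive Ricci curvature}, Geom. Funct. Anal. 20 (2010).

\bibitem{JT} A. Jaffe and C. H. Taubes, \emph{Vortices and Monopoles}, Birkh\"auser (1980).

\bibitem{LO} Y. Li and G. Orriols, \emph{Abelian Higgs vortices near a minimal surface with multiplicity}, arXiv:2612.13682.

\bibitem{MM} A. Malchiodi and M. Montenegro, \emph{Boundary concentration phenomena for a singularly perturbed elliptic problem}, Comm. Pure Appl. Math. 55 (2002).

\bibitem{PR} F. Pacard and M. Ritor\'e, \emph{From constant mean curvature hypersurfaces to the gradient theory of phase transitions}, J. Differential Geom. 64 (2003).

\bibitem{PS} A. Pigati and D. Stern, \emph{Minimal submanifolds from the abelian Higgs model}, Invent. Math. 223 (2021).

\bibitem{St} D. Stuart, \emph{Dynamics of abelian Higgs vortices in the near Bogomolny regime}, Comm. Math. Phys. 159 (1994).

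\bibitem{Ta} C. H. Taubes, \emph{On the equivalence of the first and second order equations for gauge theories}, Comm. Math. Phys. 75 (1980).

\bibitem{TW} F. Ting and J. Wei, \emph{Multi-vortex non-radial solutions to the magnetic Ginzburg-Landau equations}, Comm. Math. Phys. 317 (2013).

\end{thebibliography}

\end{document}
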